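\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{The Boltzmann equation with a confining potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cutoff Boltzmann equation, with hard or soft interactions, for a gas held in the whole space by a confining potential. The collision frequency is proportional to the density, so it vanishes rapidly at spatial infinity. We treat a class of potentials that contains all harmonic traps, the power laws $|x|^p$ with $p\ge2$, and arbitrary compactly supported modifications of these. Every confined Maxwellian solution, whether at rest, rotating or oscillating in time, is shown to be nonlinearly stable: small perturbations give unique global solutions, which converge to the Maxwellian selected by the conservation laws. The convergence is algebraic, and for the power laws we find the optimal exponent near the state of rest.
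\end{abstract}

\subjclass[2020]{35Q20, 35B35, 35B40, 82C40}
\keywords{Boltzmann equation, confining potential, time-periodic Maxwellians, global existence, asymptotic stability, optimal decay}
\maketitle
\tableofcontents

\section{Introduction}

Suppose that a rarefied gas of finite mass is kept from dispersing by an external force $-\nabla V(x)$, with no wall present. Boltzmann \cite{B} found the motions of such a gas that produce no entropy. Besides the Maxwell--Boltzmann distribution at rest, they include rigid rotations if $V$ has an axis of symmetry, and undamped oscillations if $V$ is harmonic. We ask whether a gas that starts close to one of these motions stays close to it, and how fast it relaxes.

The density $F(t,x,v)\ge0$ solves
\begin{equation}\label{BE}
DF:=\partial_tF+v\cdot\nabla_xF-\nabla V\cdot\nabla_vF=Q(F,F),\qquad F|_{t=0}=F_0,
\end{equation}
where $z=(x,v)\in\R^3\times\R^3$. The collision operator is $Q(f,g)=Q_+(f,g)-\nu[f]g$, with
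\[
Q_+(f,g)=\int_{\R^3}\int_{\mathbb S^2}Bf(v_*')g(v')\dd\omega\dd v_*,\qquad
\nu[f]=\int_{\R^3}\int_{\mathbb S^2}Bf(v_*)\dd\omega\dd v_*,
\]
and $v'=v-[(v-v_*)\cdot\omega]\omega$, $v_*'=v_*+[(v-v_*)\cdot\omega]\omega$. We work under Grad's cutoff assumption
\[
B=|v-v_*|^\gamma\, b\Big(\frac{|(v-v_*)\cdot\omega|}{|v-v_*|}\Big),\qquad -3<\gamma\le1,\qquad 0<b(\tau)\le C\tau\quad(0<\tau\le1).
\]

Write $H=V(x)+|v|^2/2$. A \emph{trajectory} is a solution $z(t)=(X(t),\dot X(t))$ of $\ddot X=-\nabla V(X)$. We make two assumptions on the potential.
\begin{itemize}
\item[(A1)] $V\in C^2(\R^3)$, $V\ge1$, $V\to\infty$ at infinity, and for some $p\ge2$,
\[
x\cdot\nabla V\ge pV-C,\qquad |\nabla V|\le CV.
\]
\item[(A2)] Outside a ball, $V$ coincides with a $C^2$ potential $V_0\ge1$ that has the following property for some $C,m>0$. If $X$ is a trajectory of $V_0$ with energy $h$ and $0<\delta\le1$, then the set of time translates of $X$ can be covered by $C(h/\delta)^m$ balls of radius $\delta$ in $L^\infty(\R;\R^3)$.
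\end{itemize}
Here are the main examples. Split $\R^3$ into one, two or three orthogonal subspaces, let $x^i$ be the corresponding components of $x$, and let
\begin{equation}\label{ex}
V_0(x)=1+\sum_iV_i(|x^i|).
\end{equation}
Suppose that each $V_i\ge0$ is convex, vanishes at $0$ but not identically, defines a $C^2$ radial function, and satisfies $\rho V_i'(\rho)\ge pV_i(\rho)-C$ and $V_i'\le C(1+V_i)$. Then every $C^2$ potential $V\ge1$ that equals $V_0$ outside a ball satisfies (A1) and (A2); see Lemma \ref{lem.ex}. This covers $1+|x|^p$, and $1+\frac12\sum\omega_i^2x_i^2$ with any positive frequencies. Inside the ball no symmetry, convexity or smallness is required.

Let $\CP$ be the linear span of the thirteen functions $1$, $x$, $v$, $|x|^2$, $x\cdot v$, $x\wedge v$, $H$. Let $\CN$ be the space of functions $\psi(t,z)$ on $\R\times\R^6$ that are constant along trajectories and satisfy $\psi(t,\cdot)\in\CP$ for all $t$. Each $\psi\in\CN$ gives a conserved quantity $\int F(t)\psi(t)\dd z$ of \eqref{BE}. A \emph{confined Maxwellian} is a function
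\begin{equation}\label{conf}
\M=e^{-E},\qquad E\in\CN,\qquad \Lambda^{-1}H-\Lambda\le E\le\Lambda H\quad\text{for some }\Lambda\ge1.
\end{equation}
It solves \eqref{BE}, since $D\M=0$ and $Q(\M,\M)=0$. The states of rest $Ae^{-H/T}$ are always of this form. For $V=1+|x|^2/2$ another example is
\[
E=H+\lambda\Big(\frac{|v|^2-|x|^2}{2}\cos2t+x\cdot v\,\sin2t\Big),\qquad|\lambda|<1.
\]
This is Boltzmann's time-periodic breathing mode, which has been observed in trapped atomic gases \cite{LBCL}.

For bounded potentials the stability of the state of rest is well understood. We refer to \cite{UYZ} for small potentials in the whole space and to \cite{K} for large potentials on the torus. In those settings the equilibrium density is bounded below. In a trap, the linearized collision operator carries the factor $e^{-V(x)}$, so collisions are almost absent far from the origin.

The linearized equation with an unbounded radial potential was studied by Tabata \cite{T}. Exponential decay for linear models with confinement and several conservation laws was obtained in \cite{D,DL,CDHMMS}, for collision operators without the factor $e^{-V}$. Linear equations with one conservation law and a degenerate collision rate are treated in \cite{HL,Be}. On the nonlinear side, Bosi and C\'aceres \cite{BC} studied existence and long-time behavior for the BGK model. The closest work is that of Cao, He and Ji \cite{CHJ}, who proved the stability of the time-periodic Maxwellians, with rates, for the Landau equation in a harmonic trap. We know of no corresponding theorem for the nonlinear Boltzmann equation with any confining potential.

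We now state the results. A \emph{solution} of \eqref{BE} is a nonnegative Borel function that satisfies the equation in integrated form along every trajectory, and that on each bounded time interval is at most $Ce^{-cH}$ for some $C,c>0$. The first theorem gives global existence and stability.

\begin{theorem}\label{thm1}
Let $-3<\gamma\le1$, assume {\rm(A1)} and {\rm(A2)}, and let $\M_0$ be a confined Maxwellian. There are numbers $0<s<q_*<1$ such that for each $q\in(q_*,1)$ the following holds with some $\vep_0,C>0$. If $F_0\ge0$ and
\begin{equation}\label{data}
|F_0-\M_0(0)|\le\vep\,\M_0(0)^q,\qquad 0<\vep\le\vep_0,
\end{equation}
then \eqref{BE} has a unique global solution $F$. Moreover, there is a confined Maxwellian $\M_\infty$, with the same conserved quantities as $F$ and with $|\log(\M_\infty/\M_0)|\le C\vep H$, such that
\begin{equation}\label{stab}
|F(t,z)-\M_\infty(t,z)|\le C\vep(1+t)^{-(1-s)}\M_\infty(t,z)^s,\qquad t\ge0,\ z\in\R^6.
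\end{equation}
\end{theorem}

The second theorem gives the rate of convergence in unweighted norms.

\begin{theorem}\label{thm2}
In the setting of Theorem \ref{thm1} there is $\theta_0\in(0,1)$, depending only on $V$ and $\M_0$, with the following properties.
\begin{itemize}
\item[(i)] For each $\alpha<q/\theta_0$, after decreasing $\vep_0$,
\[
\|F(t)-\M_\infty(t)\|_{L^1\cap L^\infty(\R^6)}\le C_\alpha\,\vep(1+t)^{-\alpha}.
\]
If $\M_0$ is a state of rest, one can take $\theta_0=2/(p+2)$.
\item[(ii)] Let $V=1+|x|^p$ and $\M_0=e^{-H}$. For each small $\vep$ there is $F_0\ge0$ satisfying \eqref{data} such that $t^\alpha\|F(t)-\M_\infty(t)\|_{L^1}\to\infty$ for every $\alpha>q(p+2)/2$.
\end{itemize}
\end{theorem}

\begin{remark}
The Maxwellian $\M_0$ may have any mass, and its rotation or oscillation need not be small. Since $q<1$, the perturbation in \eqref{data} may be much larger than $\M_0$ at high energy. Assumption {\rm(A2)} is used only in Lemma \ref{lem.rec}. It restricts the dynamics at high energy, and we do not know whether it can be removed. The constants are not explicit, because one step uses compactness.
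\end{remark}

Our starting point is the a priori estimate of Duan, Wang and Zhang \cite[Section 3.2]{DWZ} for a vessel with time-periodic wall temperature; see also \cite{DHWZ}. They follow the characteristics far into the past, as for a steady problem, and bound a weighted supremum norm by a small multiple of itself plus a weaker norm. For soft interactions their collision frequency has no positive lower bound. They nevertheless lose no weight, because the weakly damped particles are the fast ones, and these soon reach the wall.

A trap has no wall, but the force can take its place. For a fast particle the linearized gain term is small compared with the loss term. A slow particle far from the origin soon falls into a much denser region, where the damping outweighs all that it gained outside. So the high energies are controlled with no loss of weight (Lemma \ref{lem.gain}). The bounded energies are handled by a Liouville theorem for solutions defined on the whole past. That step uses the iterated Duhamel formula of Vidav and Guo \cite{Vi,G} and the nondegeneracy of the Hamiltonian flow, as in \cite{K}.

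The nonlinear term raises a separate difficulty. For a perturbation of size $\M^s$ with $s<1$, it acts at a rate of order $e^{-sV}$, which exceeds the damping rate $e^{-V}$ by an unbounded factor. We compensate by time decay in the same weighted norm, and this requires a rate $t^{-\sigma}$ with $\sigma>1-s$. The virial identity provides such a rate for the initial data. Recurrence of the trajectories shows that collisions at early times do not spoil it.

Section \ref{sec2} collects facts about the potentials, the Maxwellians and the collision operator. Theorem \ref{thm1} is proved in Section \ref{sec3}, and Theorem \ref{thm2} in Section \ref{sec4}.

\medskip
\noindent{\it Notations.} The letters $C$ and $c$ denote positive constants that may change between occurrences, and $A\sim A'$ means $cA\le A'\le CA$. We write $\br\xi=(1+|\xi|^2)^{1/2}$. In an integral along a trajectory, all functions are evaluated at $(\tau,z(\tau))$. The arrow $\rightharpoonup$ denotes weak-$*$ convergence in $L^\infty_{\rm loc}$. We write $f\perp\CN$ if $\int f(t)\psi(t)\dd z=0$ for all $\psi\in\CN$ at the times considered.

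\section{Preliminaries}\label{sec2}

Integrating the first inequality of (A1) along rays gives $V\ge c|x|^p$. Hence $|x|^2+|v|^2\le CH$. The flow is global and $C^1$, and it preserves $H$ and the Lebesgue measure.

\begin{lemma}\label{lem.ex}
The potentials described after \eqref{ex} satisfy {\rm(A1)} and {\rm(A2)}.
\end{lemma}

\begin{proof}
(A1) is immediate. The components of a trajectory of $V_0$ move independently, so it suffices to prove the covering property for one component $y(t)$. Let $e=V_i(|y|)+|\dot y|^2/2$. We may assume $e>0$, and we have $|y|\le\varrho:=C\sqrt h$. The function $\chi=|y|^2/2$ satisfies
\[
\ddot\chi=2e-g(|y|),\qquad g(\rho)=2V_i(\rho)+\rho V_i'(\rho).
\]
By convexity, $g'\ge3V_i'\ge0$ and $g\le3\rho V_i'$.

An interval on which $\dot\chi\ne0$ splits into two subintervals, on which $g(|y|)\le e$ and $g(|y|)>e$ respectively. On the first, $\ddot\chi\ge e$, so its length is at most $2\varrho/\sqrt e$. On the second, $\zeta=\dot\chi$ solves $\ddot\zeta+|y|^{-1}g'(|y|)\zeta=0$, and the coefficient is at least $e/\varrho^2$. By Sturm's comparison theorem its length is at most $\pi\varrho/\sqrt e$.

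Hence $\dot\chi$ has zeros $t_1<t_2$ with $t_2-t_1\le C\varrho/\sqrt e$. At these times $y\perp\dot y$, so uniqueness gives $y(2t_j-t)=O_jy(t)$ with orthogonal maps $O_j$. Thus $y(t+P)=O_2O_1y(t)$ for $P=2(t_2-t_1)$. Every translate of $y$ is therefore of the form $Oy(\cdot+\tau)$ with $O$ orthogonal and $0\le\tau\le P$. Since $|y|+P|\dot y|\le C\varrho$, these functions are covered by $C(\varrho/\delta)^4$ balls of radius $\delta$.
\end{proof}

The next lemma is Boltzmann's classification \cite{B}; see also \cite{CDHMMS}.

\begin{lemma}\label{lem.N}
Let $\psi\in L^\infty_{\rm loc}(\R\times\R^6)$ satisfy $D\psi=0$. Suppose that $\psi(t,x,\cdot)$ is a linear combination of $1,v,|v|^2$ for almost every $(t,x)$. Then $\psi$ agrees almost everywhere with an element of $\CN$.
\end{lemma}

\begin{proof}
The function $\psi$ is transported by the flow, so it is continuous in time with values in $L^1_{\rm loc}$. As $\CP$ has finite dimension, it suffices to show $\psi(t)\in\CP$ after mollifying in $t$. Write $\psi=\psi_2H+\psi_1\cdot v+\psi_0$, with coefficients depending on $(t,x)$. The terms of degree three, two and one in $v$ in the equation $D\psi=0$ give
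\[
\nabla\psi_2=0,\qquad\nabla\psi_1+(\nabla\psi_1)^{\sf T}=-\psi_2'I,\qquad\partial_t\psi_1+\nabla\psi_0=0.
\]
So $\psi_1=-\frac12\psi_2'x+A(t)x+w(t)$ with $A$ antisymmetric. Since $\partial_t\psi_1$ is a gradient, $A'=0$. Then $\psi_0-\frac14\psi_2''|x|^2+w'\cdot x$ depends only on $t$.
\end{proof}

An element of $\CN$ is determined by its value at $t=0$, so $\dim\CN\le13$. We use the norm $\|\psi\|_\CN=\sup|\psi|/H$. Time translations act on $\CN$ as a continuous group of isometries. In particular, elements of $\CN$ are smooth in $t$.

In the rest of this section $\M=e^{-E}$ satisfies \eqref{conf}, and constants depend on $E$ only through $\Lambda$. Completing the square gives
\[
E=U(t,x)+\tfrac12|\xi|^2,\qquad\xi=\frac{v-u(t,x)}{\sqrt{T(t)}},\qquad\Lambda^{-1}\le T\le\Lambda.
\]
Here $u$ and $U-V/T$ are polynomials in $x$, of degree at most one and two, with bounded coefficients. Therefore
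\begin{equation}\label{basic}
H\sim V+|\xi|^2,\qquad-\Lambda\le U\le\Lambda V,\qquad|\nabla_xU|\le CV.
\end{equation}
If $\tilde E$ also satisfies \eqref{conf}, then the formula $U=\min_vE$ shows that
\begin{equation}\label{UU}
|U-\tilde U|\le CV\|E-\tilde E\|_\CN.
\end{equation}
The collision frequency satisfies $\nu[\M]\sim e^{-U}\br\xi^\gamma$.

For $0<r<1$ we define
\[
W_r=H^{-2}\M^r,\qquad\|f(t)\|_r=\sup_z\frac{|f(t,z)|}{W_r(t,z)}.
\]
The weight $W_r$ is constant along trajectories. If $F=\M+f$, then \eqref{BE} becomes
\begin{equation}\label{eqf}
Df+\nu[F]f=Kf+Q_+(f,f),\qquad Kf=Q_+(\M,f)+Q_+(f,\M)-\nu[f]\M.
\end{equation}

\begin{lemma}\label{lem.Q}
For $0<r\le s<1$,
\begin{align}
|\nu[f]|&\le Ce^{-rU}\br\xi^\gamma\|f\|_r,\label{nu}\\
|Kf|&\le Ce^{-U}\br\xi^{\gamma-2}W_r\|f\|_r,\label{K}\\
|Q_+(f,g)|&\le Ce^{-sU}\br\xi^{\gamma-2}W_r\|f\|_s\|g\|_r.\label{Q}
\end{align}
The same estimates hold if $H^{-2}$ is replaced by $H^{-3/2}$ in the weights.
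\end{lemma}

\begin{proof}
Let $W=H^{-\beta}\M^r$ with $\beta\in\{3/2,2\}$, and suppress $(t,x)$. The bound \eqref{nu} is clear.

By the cutoff assumption, the images of $b\dd\omega$ under $\omega\mapsto\xi'$ and $\omega\mapsto\xi_*'$ are dominated by a multiple of the uniform probability measure on the sphere with diameter $[\xi,\xi_*]$. A sphere meets a ball of radius $\varrho$ in a set of area at most $4\pi\varrho^2$. Hence $\int b\,(\br{\xi'}^{-3}+\br{\xi_*'}^{-3})\dd\omega\le C\br{\xi-\xi_*}^{-2}$, and
\begin{equation}\label{sph}
\iint Be^{-r|\xi_*|^2/2}\big(\br{\xi'}^{-3}+\br{\xi_*'}^{-3}\big)\dd\omega\dd v_*\le C\br\xi^{\gamma-2}.
\end{equation}
Since $\M(v')\M(v_*')=\M(v)\M(v_*)$ and $H(v)\le H(v')+H(v_*')$, we have
\[
W(v')W(v_*')\le CW(v)e^{-rU}e^{-r|\xi_*|^2/2}\big(\br{\xi'}^{-3}+\br{\xi_*'}^{-3}\big).
\]
This gives \eqref{Q} for $s=r$. The general case follows from $\M^{s-r}\le e^{-(s-r)U}$.

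By \eqref{basic} we also have $H(v)\le CH(v')\br{\xi_*'}^2$. Thus
\[
\M(v_*')W(v')\le CW(v)\M(v_*)^r\M(v_*')^{1-r}\br{\xi_*'}^{2\beta}
\le CW(v)e^{-U}e^{-r|\xi_*|^2/2}\br{\xi_*'}^{-3},
\]
and likewise with $v'$ and $v_*'$ exchanged. So \eqref{sph} bounds the first two terms of $Kf$. For the third, use $\nu[W]\le CV^{-\beta}e^{-rU}\br\xi^\gamma$ and $H\le CV\br\xi^2$.
\end{proof}

We also need a qualitative property of $K$. The image of $B\dd\omega\dd v_*$ under the map $(\omega,v_*)\mapsto(v'-v,v_*'-v)$ does not depend on $v$. By Carleman's representation, both of its marginals vanish on Lebesgue null sets. Hence
\begin{equation}\label{ker}
Kf(t,x,v)=\int\mathsf k(t,x,v,w)f(t,x,w)\dd w,
\end{equation}
where $(E,t,x,v)$ enters only through a translation by $v$ and the Gaussian factor $\M$. By dominated convergence and the continuity of translations in $L^1$, the kernel depends continuously on $(E,t,x,v)$ as an element of $L^1(e^{-c|w|^2}\dd w)$, for each $c>0$.

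\begin{lemma}\label{lem.loc}
Let $F_0\ge0$ and $\|F_0\|_r<\infty$. Then \eqref{BE} has a solution on a time interval whose length depends only on $r$, $\Lambda$ and $\|F_0\|_r$, and $\|F(t)\|_r\le2\|F_0\|_r$ there. Solutions are unique, and they conserve $\int F\psi\dd z$ for all $\psi\in\CN$.
\end{lemma}

\begin{proof}
Set $F^0=0$ and solve $DF^{j+1}+\nu[F^j]F^{j+1}=Q_+(F^j,F^j)$ with datum $F_0$. The iterates are nonnegative. By \eqref{Q}, $\|F^{j+1}(t)\|_r\le\|F_0\|_r+C\int_0^t\|F^j\|_r^2\dd\tau$, which gives the stated bound for a short time. The differences $d^j=F^{j+1}-F^j$ satisfy
\[
Dd^j+\nu[F^j]d^j=Q_+(F^j,d^{j-1})+Q_+(d^{j-1},F^{j-1})-\nu[d^{j-1}]F^j.
\]
Measure them with the weight $H^{1/2}W_r$. By Lemma \ref{lem.Q} and $\br\xi^\gamma\le CH^{1/2}$, the norm of the right side is at most $C\|F_0\|_r$ times that of $d^{j-1}$. So the iteration converges.

The same estimate gives uniqueness, since any two solutions are bounded by a multiple of $W_r$ for small $r$. The conservation laws follow from $D\psi=0$ and $\int Q(F,F)\psi\dd v=0$.
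\end{proof}

\section{Existence and stability of global solutions}\label{sec3}

Fix the Maxwellian $\M_0=e^{-E_0}$ of Theorem \ref{thm1}. The limit $\M_\infty$ depends on the datum, so we need estimates that are uniform on the set
\[
\CE_\eta=\Big\{E\in\CN:\ \inf_{h\in\R}\|E-E_0(\cdot+h)\|_\CN\le\eta\Big\}.
\]
This set is compact and invariant under time translations. For all small $\eta$ its elements satisfy \eqref{conf} with one value of $\Lambda$.

\subsection{Estimates along trajectories}

For $E\in\CE_\eta$ and a given trajectory, set
\[
a=c_0e^{-U}\br\xi^{\gamma-1},\qquad k=e^{-U}\br\xi^{\gamma-2},\qquad G(\tau,t)=\exp\Big(-\int_\tau^ta\Big),
\]
where $c_0>0$ is so small that $\nu[\M]\ge2a$. Thus $a$ is a lower bound for the damping, and $k$ is the gain rate in \eqref{K}. Note that
\begin{equation}\label{abound}
cH^{-2}e^{-U}\le a\le c_0e^{-U}.
\end{equation}

\begin{lemma}\label{lem.damp}
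There is $\theta_0\in(0,1)$, equal to $2/(p+2)$ if $\M_0$ is a state of rest, with the following property. For each $\theta\in(\theta_0,1)$ there are $\eta,c,C>0$ such that, for all $E\in\CE_\eta$ and all trajectories,
\begin{equation}\label{damp}
G(\tau,t)\le C\exp\big(-c(t-\tau)e^{-\theta E}\big),\qquad\tau\le t.
\end{equation}
\end{lemma}

\begin{proof}
We first show that, for $E=E_0$ and hence for its time translates,
\begin{equation}\label{vir}
\int_\tau^tU\le(t-\tau)(\theta_0E+C)+CH.
\end{equation}
For a state of rest this follows, with $\theta_0=2/(p+2)$, from $|x\cdot v|\le CH$ and
\[
\frac{\rm d}{{\rm d}t}(x\cdot v)=|v|^2-x\cdot\nabla V\le2H-(p+2)V+C.
\]
In general, $E-V/T$ is a polynomial of degree two in $z$ with bounded coefficients. So (A1) gives $x\cdot\nabla_xE+v\cdot\nabla_vE\ge2E-C\sqrt H$. Differentiating $DE=0$ in $v$ gives $D\nabla_vE=-\nabla_xE$. Since $\nabla_vE=\xi/\sqrt T$, we obtain
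\begin{align*}
\frac{\rm d}{{\rm d}t}(x\cdot\nabla_vE)&=v\cdot\nabla_vE-x\cdot\nabla_xE\le-2E+C\sqrt H\br\xi\\
&\le-E+C_1\big(1+\tfrac12|\xi|^2\big)=(C_1-1)E-C_1U+C_1
\end{align*}
for some $C_1>1$. As $|x\cdot\nabla_vE|\le CH$, this proves \eqref{vir} with $\theta_0=1-1/C_1$.

Now let $E\in\CE_\eta$. By \eqref{vir} and \eqref{UU},
\[
\frac1\ell\int_\tau^{\tau+\ell}U\le\theta_0E+C(\eta+\ell^{-1})H+C\le\frac{\theta_0+\theta}2E+C
\]
if $\eta$ is small and $\ell$ is large. Jensen's inequality and \eqref{abound} give $\int_\tau^{\tau+\ell}a\ge ce^{-\theta E}$. Summing over consecutive intervals of length $\ell$ proves \eqref{damp}.
\end{proof}

From now on $\theta\in(\theta_0,1)$ is fixed, $\CE$ denotes the corresponding set $\CE_\eta$, and all constants are uniform for $E\in\CE$. A consequence of \eqref{damp} is
\begin{equation}\label{trade}
G(\tau,t)W_{r'}\le C(1+t-\tau)^{-(r'-r)/\theta}W_r,\qquad0<r<r'<1.
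\end{equation}
The next lemma shows that the damping dominates the gain at high energy.

\begin{lemma}\label{lem.gain}
Along every trajectory, $\displaystyle\int_{-\infty}^tG(\tau,t)k\dd\tau\le CH^{-1/2}$.
\end{lemma}

\begin{proof}
At the times when $|\xi|^2\ge(1-\theta)E$ we have $\br\xi^2\ge cH$, so $k\le CH^{-1/2}a$. These times contribute at most $CH^{-1/2}$, because $\int_{-\infty}^tGa\dd\tau\le1$.

At the other times $U\ge\frac{1+\theta}2E$, so $k\le e^{-(1+\theta)E/2}$. By \eqref{damp}, $\int_{-\infty}^tG\dd\tau\le Ce^{\theta E}$. These times therefore contribute at most $Ce^{-(1-\theta)E/2}\le CH^{-1/2}$.
\end{proof}

To insert a decaying function of time in this integral, we must exclude particles that visit a dense region early and then avoid it for a very long time. This is the role of (A2). Put $n=2m+15$ and $\sigma_0=1/(8n+4)$.

\begin{lemma}\label{lem.rec}
For $0\le\sigma\le\sigma_0$ and $t\ge0$, along every trajectory,
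\begin{equation}\label{rec}
\int_0^tG(\tau,t)k\,(1+\tau)^{-\sigma}\dd\tau\le CH^{-1/4}(1+t)^{-\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Write $U(\tau)=U(\tau,X(\tau))$. We claim that
\begin{equation}\label{ret}
\int_\tau^ta\ge cH^{-n}(t-\tau)e^{-U(\tau)},\qquad\tau<t.
\end{equation}

Let $(\tau_1,\tau_2)$ be a bounded interval during which $X$ stays outside the closed ball in (A2). On it, $X$ agrees with a trajectory $X_0$ of $V_0$ with energy $H$. Let $\delta=1/H$. The set $\CE$ is covered by $CH^{13}$ balls of radius $\delta$. Together with (A2), this shows that $\R$ is a union of at most $CH^{2m+13}$ closed sets such that, for $h$ and $h'$ in the same set,
\[
\|X_0(\cdot+h-h')-X_0\|_{L^\infty}\le2\delta,\qquad\|E(\cdot+h-h')-E\|_\CN\le2\delta.
\]
One of these sets meets $[0,\tau_2-\tau_1]$ in a set $I$ of measure at least $cH^{-2m-13}(\tau_2-\tau_1)$. For $h\in I-\min I$, the bounds \eqref{basic} and \eqref{UU} give $U(\tau_1+h)\le U(\tau_1)+C$. Here we have used that $V\le CH$ within distance $2$ of $X(\tau_1)$, by (A1). In view of \eqref{abound}, this proves \eqref{ret} for the interval $(\tau_1,\tau_2)$.

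In general, $(\tau,t)$ is the union of the set of times spent in the closed ball and countably many intervals of the kind just treated. Each of these intervals starts either at time $\tau$ or at a point of the ball. In the ball, $U\le C\le U(\tau)+C+\Lambda$. Adding the contributions proves \eqref{ret}.

Since $ye^{-y}\le1$, it follows from \eqref{ret} that
\begin{equation}\label{early}
G(\tau,t)k\le G(\tau,t)e^{-U(\tau)}\le\frac{CH^n}{t-\tau}.
\end{equation}
For $t\le1$, \eqref{rec} follows from Lemma \ref{lem.gain}. For $t\ge1$, split the integral at $\lambda t$, where $\lambda=\frac12H^{-2n-1}$. By Lemma \ref{lem.gain}, the part over $[\lambda t,t]$ is at most $CH^{-1/2}(\lambda t)^{-\sigma}\le CH^{-1/4}t^{-\sigma}$. By \eqref{early}, the part over $[0,\lambda t]$ is at most $CH^n\lambda^{1-\sigma}t^{-\sigma}\le CH^{-1/2}t^{-\sigma}$.
\end{proof}

\subsection{Linear problem}

We turn to the linearized equation on the whole past,
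\begin{equation}\label{lin}
Df+\nu[\M]f=Kf\qquad\text{in }(-\infty,0)\times\R^6.
\end{equation}
Its bounded solutions with Gaussian decay satisfy $f=\CS f$ almost everywhere, where
\[
\CS g(t,z)=\int_{-\infty}^t\exp\Big(-\int_\tau^t\nu[\M]\Big)Kg\dd\tau
\]
and the integrals are taken along the trajectory through $(t,z)$. By \eqref{K} and Lemma \ref{lem.gain},
\begin{equation}\label{S}
|\CS g|\le C_rH^{-1/2}W_r\sup_{t\le0}\|g(t)\|_r,\qquad0<r<1.
\end{equation}

\begin{lemma}\label{lem.comp}
Let $E_j\to E$ in $\CE$, let $\CS_j$ be the corresponding operators, and let $|g_j|\le Ce^{-cH}$ on $(-\infty,0]\times\R^6$. If $g_j\to0$ locally uniformly, then so does $\CS_jg_j$. If $g_j\rightharpoonup0$, then $\CS_j^2g_j\to0$ locally uniformly.
\end{lemma}

\begin{proof}
By \eqref{S}, the functions $\CS_jg_j$ satisfy a bound of the same form as $g_j$. Call $(g_j)$ \emph{fibrewise null} if $g_j(t_j,x_j,\cdot)\rightharpoonup0$ for every convergent sequence $(t_j,x_j)$. Both assertions follow from the two steps below.

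\medskip
\noindent\underline{Step 1}. \emph{If $(g_j)$ is fibrewise null, then $\CS_jg_j\to0$ locally uniformly.} Let $(t_j,z_j)$ converge, and write $\CS_jg_j(t_j,z_j)$ as an integral over $\ell=t_j-\tau>0$. The integrand tends to zero for each $\ell$, by the continuity of the kernel \eqref{ker}. It is bounded by $Ce^{-c\ell}$, because $\nu[\M_j]$ is bounded below on sets of bounded energy. So the integral tends to zero.

\medskip
\noindent\underline{Step 2}. \emph{If $g_j\rightharpoonup0$, then $(\CS_jg_j)$ is fibrewise null.} Let $(t_j,x_j)\to(t,x)$. Denote by $X(\ell;x,v)$ the trajectory that starts from $(x,v)$ at time $0$, and set $J(\ell)=\partial_vX(-\ell;x,v)$. Then $J''=-\nabla^2V(X)J$, $J(0)=0$ and $J'(0)=-I$. In particular $J^{\sf T}J'$ is symmetric.

If $J(\ell_0)e=0$ with $e\ne0$, then $J'(\ell_0)e$ is nonzero by uniqueness, and it is orthogonal to the range of $J(\ell_0)$ by this symmetry. In a basis adapted to the kernel we find $\det J(\ell)=(\ell-\ell_0)^d(c_1+o(1))$, with $c_1\ne0$ and $d=\dim\ker J(\ell_0)$. So the zeros of $\det J$ are isolated in $\ell$, and the open set $\{(\ell,v):\det J\ne0\}$ has full measure.

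For $\phi\in C_c(\R^3)$, write $\int\CS_jg_j(t_j,x_j,v)\phi(v)\dd v$ as an integral over $(\ell,v)$. The integrand is bounded by $Ce^{-c\ell}|\phi(v)|$. Up to an arbitrarily small error, uniformly in $j$, a partition of unity reduces us to finitely many integrals with continuous cutoffs supported in small balls where $\det J\ne0$. On each ball the maps
\[
(\ell,v)\mapsto(\tau,y)=\big(t_j-\ell,\,X(-\ell;x_j,v)\big)
\]
converge in $C^1$ to a diffeomorphism, and they are diffeomorphisms for large $j$. After this change of variables and \eqref{ker}, each integral takes the form
\[
\iiint g_j(\tau,y,w)\,\Theta_j(\tau,y,w)\dd w\dd y\dd\tau.
\]
As functions of $(\tau,y)$ with values in $L^1(e^{-c|w|^2}\dd w)$, for any $c>0$, the $\Theta_j$ are supported in a fixed compact set and converge uniformly. Since $g_j\rightharpoonup0$ with a uniform Gaussian bound, these integrals tend to zero.
\end{proof}

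\begin{lemma}\label{lem.liou}
Let $E\in\CE$ and $0<r<1$. Suppose that $f$ solves \eqref{lin} in the sense of distributions, that $|f|\le W_r$, and that $f\perp\CN$ for almost every $t$. Then $f=0$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator function of $\{H>R\}$. By \eqref{S}, for large $R$ the operator $\chi\CS$ has norm at most $1/2$ for both weights $W_r$ and $W_{3/4}$. From $f=(1-\chi)f+\chi\CS f$ we get $f=\sum_{i\ge0}(\chi\CS)^i(1-\chi)f$. Hence $|f|\le CW_{3/4}$.

It follows that $e(t)=\int f^2\M^{-1}\dd z$ is bounded. Put $\psi=f/\M$ and $\Delta\psi=\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)$. Since $D\M=0$, the usual symmetrization gives
\[
e'(t)=-\frac12\int B\,\M(v)\M(v_*)(\Delta\psi)^2\dd\omega\dd v_*\dd z.
\]
So $e$ is nonincreasing, and the right side is integrable over $(-\infty,0)$.

Let $f_j=f(\cdot-j)$ and $E_j=E(\cdot-j)$. Along a subsequence, $E_j\to\bar E\in\CE$ and $f_j\rightharpoonup\bar f=e^{-\bar E}\bar\psi$ on $\R\times\R^6$. The limit solves the linearized equation at $e^{-\bar E}$, and $\bar f\perp\CN$ because $\CN$ is translation invariant. The dissipation of $f_j$ on any bounded time interval tends to zero. By weak lower semicontinuity, $\Delta\bar\psi=0$ almost everywhere.

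By the classification of collision invariants \cite[Section 3.1]{CIP}, $\bar\psi$ is a combination of $1,v,|v|^2$ for almost every $(t,x)$. The collision term then vanishes, so $D\bar\psi=0$, and Lemma \ref{lem.N} gives $\bar\psi\in\CN$. Orthogonality now reads $\int e^{-\bar E}\bar\psi^2\dd z=0$. Thus $f_j\rightharpoonup0$.

By Lemma \ref{lem.comp}, $f_j=\CS_j^2f_j\to0$ almost everywhere in $\{t<0\}$. Dominated convergence gives $\int_{-j-1}^{-j}e\dd t\to0$ along the subsequence. As $e$ is nonnegative and nonincreasing, $e=0$.
\end{proof}

\subsection{A priori $L^\infty$ estimate}

We first treat the bounded energies.

\begin{proposition}\label{prop.core}
Let $0<r<1$, $R\ge1$ and $\delta>0$. There are $L,\vep_1>0$ with the following property. Let $E\in\CE$, and let $F=\M+f$ be a solution on $[t-L,t]$ with $f\perp\CN$ and $A:=\sup_{[t-L,t]}\|f\|_r\le\vep_1$. Then
\[
|f(t,z)|\le\delta AW_r(t,z)\qquad\text{whenever }H(z)\le R.
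\]
\end{proposition}

\begin{proof}
Otherwise, after a time translation, there are counterexamples $\M_j+A_jf_j$ on $[-j,0]$ with $0<A_j\le1/j$ and $\|f_j\|_r\le1$, and there are points $z_j\in\{H\le R\}$ with $|f_j(0,z_j)|\ge c>0$. Extend $f_j$ by zero to $t<-j$. On $[-j,0]$ we have
\[
Df_j+\nu[\M_j]f_j=K_jf_j+A_jQ(f_j,f_j),
\]
and the last term tends to zero uniformly by Lemma \ref{lem.Q}.

Along a subsequence, $E_j\to E\in\CE$ and $f_j\rightharpoonup f$. By the continuity of the kernel \eqref{ker}, the limit satisfies the hypotheses of Lemma \ref{lem.liou}. So $f=0$.

Let $e_j=f_j-\CS_jf_j$. By \eqref{S}, $|e_j|\le Ce^{-cH}$. Duhamel's formula from time $-j$ shows that $e_j\to0$ locally uniformly. Lemma \ref{lem.comp} then shows that
\[
f_j=\CS_j^2f_j+\CS_je_j+e_j\to0
\]
locally uniformly in $(-\infty,0]\times\R^6$. This contradicts the choice of $z_j$.
\end{proof}

We now fix the exponents. Set
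\begin{equation}\label{sq}
s=1-\tfrac12\theta_0\sigma_0,\qquad q_*=s+\theta_0(1-s).
\end{equation}
Let $q'$ satisfy
\begin{equation}\label{q'}
s+\theta(1-s)<q'<1,
\end{equation}
and put $\sigma=(q'-s)/\theta$. Then $1-s<\sigma<\sigma_0/2$.

\begin{proposition}\label{prop.main}
There are $\vep_2,C>0$ with the following property. Let $E\in\CE$ and $F_0=\M(0)+f_0\ge0$, with $f_0\perp\CN$ and $\|f_0\|_{q'}\le\vep\le\vep_2$. Then the solution $F=\M+f$ is global, and for $0\le\tau\le t$, along every trajectory,
\begin{equation}\label{main}
\|f(t)\|_s\le C\vep(1+t)^{-\sigma},\qquad\exp\Big(-\int_\tau^t\nu[F]\Big)\le CG(\tau,t).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem.loc}, the solution exists as long as $\|f\|_s$ stays bounded, and $f\perp\CN$. Since $\nu[F]\ge0$, equation \eqref{eqf} and Lemma \ref{lem.Q} give
\begin{equation}\label{gron}
\|f(t)\|_s\le\|f(t_1)\|_s+C\int_{t_1}^t\big(\|f\|_s+\|f\|_s^2\big)\dd\tau,\qquad t_1\le t.
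\end{equation}
In particular, $N(t)=\sup_{0\le\tau\le t}(1+\tau)^\sigma\|f(\tau)\|_s$ is continuous, and $N(0)\le C\vep$. It suffices to find $\vep_3\in(0,1]$ such that $N(t)\le\vep_3$ implies $N(t)\le C\vep$. We write $N=N(t)$.

\medskip
\noindent\underline{Step 1}. \emph{The damping.} By \eqref{nu}, at time $\tau\le t$,
\[
|\nu[f]|\le C_2(1+\tau)^{-\sigma}e^{(1-s)U}\nu[\M].
\]
Where $C_2(1+\tau)^{-\sigma}e^{(1-s)U}\le\frac12$, we get $\nu[F]\ge a$. Elsewhere $\nu[F]\ge0$, and \eqref{abound} gives $a\le C(1+\tau)^{-\sigma/(1-s)}$. In both cases
\[
\nu[F]\ge a-C(1+\tau)^{-\sigma/(1-s)}.
\]
The last term is integrable in time, because $\sigma>1-s$. This proves the second inequality in \eqref{main}.

\medskip
\noindent\underline{Step 2}. \emph{Duhamel's formula.} Integrate \eqref{eqf} along the trajectory through $(t,z)$. By Step 1, Lemma \ref{lem.Q} and \eqref{trade},
\begin{align*}
\frac{|f(t,z)|}{W_s}\le{}&C\vep(1+t)^{-\sigma}+CN\int_0^tG(\tau,t)k\,(1+\tau)^{-\sigma}\dd\tau\\
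&+CN^2\int_0^tG(\tau,t)e^{-sU}\br\xi^{\gamma-2}(1+\tau)^{-2\sigma}\dd\tau.
\end{align*}
Distinguishing the cases $e^U\le1+t$ and $e^U>1+t$, we see that
\begin{equation}\label{split}
e^{-sU}\br\xi^{\gamma-2}\le(1+t)^{1-s}k+(1+t)^{-s}.
\end{equation}
We apply Lemma \ref{lem.rec} with the exponents $\sigma$ and $2\sigma$. The last integral is at most $C(1+t)^{1-s-2\sigma}\le C(1+t)^{-\sigma}$, and we obtain
\begin{equation}\label{tail}
(1+t)^\sigma\frac{|f(t,z)|}{W_s}\le C_3\big(\vep+H^{-1/4}N+N^2\big).
\end{equation}

\medskip
\noindent\underline{Step 3}. \emph{Closing the estimate.} Choose $R\ge1$ with $C_3R^{-1/4}\le\frac14$. Let $L$ and $\vep_1$ be given by Proposition \ref{prop.core} for $r=s$ and $\delta=\frac14$. Set $\vep_3=\min\{1,\vep_1,1/(4C_3)\}$.

For $t\le2L$, \eqref{gron} and Gronwall's inequality give $N\le C\vep$. For $t\ge2L$, we use \eqref{tail} where $H>R$ and Proposition \ref{prop.core} where $H\le R$. Since $2^\sigma\le2$, in every case
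\[
(1+t)^\sigma\|f(t)\|_s\le C\vep+\tfrac12N.
\]
The same bound holds at all earlier times, so $N\le2C\vep$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Let $s$ and $q_*$ be as in \eqref{sq}, and let $q\in(q_*,1)$. Choose $\theta>\theta_0$ and $q'<q$ so close to $\theta_0$ and $q$ that \eqref{q'} holds.

Consider the map that sends $E\in\CN$ to the linear form $\psi\mapsto\int e^{-E(0)}\psi(0)\dd z$ on $\CN$. It is smooth near $E_0$. Its derivative at $E_0$ is the negative definite bilinear form $-\int\M_0(0)\phi(0)\psi(0)\dd z$. By the inverse function theorem and \eqref{data}, there is a unique $E_\infty$ near $E_0$ such that $\M_\infty=e^{-E_\infty}$ satisfies $F_0-\M_\infty(0)\perp\CN$. Moreover $\|E_\infty-E_0\|_\CN\le C\vep$.

For small $\vep$ we thus have $E_\infty\in\CE$ and, at time $0$,
\[
|F_0-\M_\infty|\le\vep\M_0^q+C\vep He^{C\vep H}\M_0\le C\vep H^{-2}\M_\infty^{q'}.
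\]
Proposition \ref{prop.main} applies with $\M=\M_\infty$. It gives a global solution, and \eqref{stab} follows because $\sigma>1-s$. Uniqueness was shown in Lemma \ref{lem.loc}. \qed

\section{Rate of convergence}\label{sec4}

Once the solution is known to decay in one weighted norm, faster rates follow in the weaker ones.

\begin{proposition}\label{prop.rate}
Under the assumptions of Proposition \ref{prop.main}, for each $0<r<s$,
\[
\|f(t)\|_r\le C_r\,\vep(1+t)^{-\sigma_r},\qquad\sigma_r=\frac{q'-r}\theta.
\]
\end{proposition}

\begin{proof}
Let $A=\sup_{[t/2,t]}\|f\|_r$. By \eqref{main}, $A\le C\vep(1+t)^{-\sigma}$. We integrate \eqref{eqf} from $t/2$ to $t$ and use both inequalities in \eqref{main}.

By \eqref{trade}, the term coming from $f(t/2)$ is at most $C\vep(1+t)^{-\sigma_r}W_r$. By \eqref{K} and Lemma \ref{lem.gain}, the term $Kf$ contributes at most $CH^{-1/2}AW_r$. By \eqref{Q}, \eqref{split} and Lemma \ref{lem.gain}, the term $Q_+(f,f)$ contributes at most $C(1+t)^{1-s-\sigma}AW_r$. Hence
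\begin{equation}\label{half}
\frac{|f(t,z)|}{W_r}\le C\vep(1+t)^{-\sigma_r}+C_4\big(H^{-1/2}+(1+t)^{1-s-\sigma}\big)A.
\end{equation}

Let $\delta=2^{-\sigma_r-1}$, and choose $R\ge1$ with $C_4R^{-1/2}\le\delta/2$. Let $L$ and $\vep_1$ be given by Proposition \ref{prop.core} for these $r$, $R$ and $\delta$. There is $t_r\ge2L$ such that $A\le\vep_1$ and $C_4(1+t)^{1-s-\sigma}\le\delta/2$ for $t\ge t_r$. Using \eqref{half} where $H>R$ and Proposition \ref{prop.core} where $H\le R$, we get
\[
(1+t)^{\sigma_r}\|f(t)\|_r\le C\vep+\tfrac12\sup_{0\le\tau\le t}(1+\tau)^{\sigma_r}\|f(\tau)\|_r,\qquad t\ge t_r.
\]
For $t\le t_r$ the left side is at most $C\vep$ by \eqref{main}. Taking the supremum over a bounded time interval and absorbing the last term completes the proof.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm2}.} Let $\theta_0$ be as in Lemma \ref{lem.damp}.

(i) In the proof of Theorem \ref{thm1} we may also require $q'/\theta>\alpha$. Choose $r>0$ so small that $\sigma_r\ge\alpha$. The claim follows from Proposition \ref{prop.rate}, because $W_r\le Ce^{-cH}$.

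(ii) Here $\theta_0=2/(p+2)$, $U=V$ and $\xi=v$. Choose $\psi\in\CN$ such that $g=\M_0^q-\psi(0)\M_0$ is orthogonal to $\CN$ at time $0$. Then $|g|\le C_5\M_0^q$, and $g\ge\frac12\M_0^q$ for large $H$. For small $\vep$, the datum $F_0=\M_0+\vep g/C_5$ is nonnegative and satisfies \eqref{data}, and $\M_\infty=\M_0$. We show that the excess mass on nearly circular orbits survives for a long time.

Given $\alpha>q/\theta_0$, fix $q/\alpha<\vartheta'<\vartheta<\theta_0$. The function
\[
\Gamma=|x\wedge v|\,(H-1)^{-1/p-1/2}
\]
is invariant under the flow and under the dilations $(x,v)\mapsto(\lambda^{1/p}x,\lambda^{1/2}v)$. It attains its maximum exactly where $x\perp v$ and $|v|^2=p|x|^p$, and there $|x|^p=\theta_0(H-1)$. Let $\Sigma$ be the open set where $\Gamma$ is sufficiently close to its maximum. By compactness of $\{H=2\}$ and scaling, $V\ge\vartheta H$ on $\Sigma$. By scaling again, the invariant sets $\Sigma_h=\Sigma\cap\{h\le H\le h+1\}$ have measure at least $c>0$ for $h\ge1$.

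Let $t$ be large and $h=(\log t)/\vartheta'$. By \eqref{stab}, along each trajectory in $\Sigma_h$,
\[
\int_0^t\nu[F]\dd\tau\le Ch^{1/2}\big(te^{-\vartheta h}+t^se^{-s\vartheta h}\big)\le1.
\]
Dropping the gain term in \eqref{BE} gives $F(t)\ge c\vep e^{-qh}$ on $\Sigma_h$. On the same set $\M_0\le e^{-h}$. Therefore, for all large $t$,
\[
\|F(t)-\M_0\|_{L^1}\ge c\vep e^{-qh}=c\vep\,t^{-q/\vartheta'}.
\]
Since $q/\vartheta'<\alpha$, this proves (ii). \qed

\end{document}
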